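# The set of Mahler measures is not closed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the set $L$ of Mahler measures of one-variable integer polynomials is not closed, as Boyd expected in 1981. An explicit missing limit point is $(2+\sqrt3)^{4/3}$. We also prove that some two-variable integer polynomials have transcendental Mahler measure. Finally, every positive algebraic number has an integer multiple that is a two-variable measure, and the multiplier can be chosen coprime to any given integer. In particular, a Mahler measure can be half an odd integer.

## 1. Introduction

For a nonzero polynomial $P$ in $k$ variables, let $m(P)$ be the mean of $\log|P|$ over the unit torus $\mathbb T^k$, and let $M(P)=e^{m(P)}$. Put
$$L_k=\{M(P):0\ne P\in\mathbb Z[x_1,\dots,x_k]\},\qquad L=L_1,\qquad L^\sharp=\bigcup_kL_k .$$

The set $L$ is a countable multiplicative semigroup. If it were closed, $1$ would be isolated in it, which would settle Lehmer's problem. Boyd [2] considered this unlikely, because it would force $M(1+x+y)=\exp L'(\chi_{-3},-1)$ to be algebraic. He conjectured instead that $L^\sharp$ is closed. This left two basic questions. Is $L$ really not closed? Is any element of $L^\sharp$ transcendental?

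### Previous results

- Boyd [2] and Lawton [9] proved that $L^\sharp\subseteq\overline L$. Boyd and Mossinghoff [3] tabulated small elements of $L_2$.
- Smyth [15] proved that the measures of integer polynomials of bounded length, in any number of variables, form a closed set.
- Elements of $L$ are Perron numbers (Adler–Marcus [1]). Conversely, every Perron number has an integer multiple in $L$ (Dubickas [5]).
- Many two-variable measures have been evaluated in terms of dilogarithms and $L$-values. Examples are the Cassaigne–Maillot formula [12] and the recent proof of the weak Chinburg conjecture by Guo and Tao [6].

To my knowledge, no element of $\overline L$ has been proved to lie outside $L$, and no element of $L^\sharp$ has been proved transcendental. We settle both questions.

### New results

**Theorem 1.** *Let*
$$P=(x^2+x+1)(x^2-4x+1)+y\,(x^2-x+1)(x^2+4x+1).$$
*Then $M(P)=(2+\sqrt3)^{4/3}\notin L$. Hence $L\ne L_2$, and $L$ is not closed. The set of Mahler measures of irreducible polynomials in $\mathbb Z[x]$ is not closed either.*

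**Theorem 2.** *For integers $k\ge50$ let*
$$P_k=32(k+1)^2(1+x)^2(k+x^2)^4+y\,(4k^2+k+4)(2k^2-3kx+2x^2)^2 .$$
*Then $M(P_k)$ is transcendental for all but finitely many $k$, and for at least one $k\in\{50,51,52\}$. In particular, $L$ has infinitely many transcendental limit points.*

**Theorem 3.** *Let $\alpha>0$ be algebraic and let $q\ge2$ be an integer. There are a positive integer $N$ coprime to $q$ and a polynomial $B\in\mathbb Z[x]$ such that*
$$M\bigl(B(x)+yB(-x)\bigr)=N\alpha .$$

So in two variables Dubickas's theorem holds without the Perron hypothesis. Taking $\alpha=1/q$ shows that an algebraic Mahler measure need not be an algebraic integer.

**Theorem 4.** *Let $a>0$ be rational, let $0<\theta<\pi$ with $\cos\theta\in\mathbb Q$, and let $q\geq2$ be an integer. Then $Na^{\theta/\pi}\in L_2$ for some positive integer $N$ coprime to $q$.*

The finiteness in Theorem 2 is ineffective, and the proof does not identify one particular transcendental $M(P_k)$. We make no claim about $M(1+x+y)$, Lehmer's problem, or the closedness of $L^\sharp$.

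### Method

Condon [4] expands $m(P(x,x^n))-m(P)$ by cutting the circle at the points where a root $y=\rho(x)$ of $P$ has modulus $1$. On each arc he expands a logarithm in a series and integrates. What survives are polylogarithmic boundary terms at the cut points, weighted by powers of $1/n$. The simplest case of this mechanism is exact: for $|w|\le1$,
$$\int_{-\theta}^{\theta}\log|1-we^{int}|\,dt=-\frac1n\operatorname{Im}\bigl[\operatorname{Li}_2(we^{in\theta})-\operatorname{Li}_2(we^{-in\theta})\bigr].\tag{1}$$

Our proofs involve similar boundary terms. We prescribe the cut points, and design the root function so that the dilogarithmic boundary terms cancel. The weight $1/n$ with $n=3$ produces the cube root in Theorem 1. A cancellation between $n=1$ and $n=2$ produces Theorem 2.

We also use two devices that appear in [6]. One is to fix a sign pattern by multiplying by a high power of an auxiliary function. The other is to isolate one embedding of a number field by weak approximation.

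### Quoted results

**(B)** (Boyd [2].) For nonzero $P\in\mathbb C[x,y]$, $M(P(x,x^n))\to M(P)$ as $n\to\infty$. Thus $L_2\subseteq\overline L$.

**(P)** ([1]; see also [14].) Every element of $L$ is a *Perron number*: a positive algebraic integer strictly larger than the moduli of its other conjugates.

**(S)** (Schinzel; see [13, Corollary 1.3].) Let $c,d\in\mathbb Z[x]$ with $c(0)d(0)\neq0$ and $c\ne\pm d$. Suppose that $x^{\deg c}c(1/x)$ and $d$ are coprime in $\mathbb Z[x]$. Suppose also that in $\mathbb Q(x)$ the function $-d(x)/c(1/x)$ is neither a $p$th power for a prime $p$ nor $-4$ times a fourth power. Then the non-cyclotomic part of $x^nc(1/x)+d(x)$ is irreducible for all large $n$.

**(E)** (Six exponentials theorem; Lang and Ramachandra, see [7, 8].) If $x_1,x_2\in\mathbb C$ are linearly independent over $\mathbb Q$, and so are $y_1,y_2,y_3\in\mathbb C$, then some $e^{x_iy_j}$ is transcendental.

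We constantly use Jensen's formula in $y$. For nonzero $A,B\in\mathbb C[x]$ it gives
$$m(A+yB)=\frac1{2\pi}\int_{-\pi}^{\pi}\log\max(|A|,|B|)(e^{it})\,dt=m(B)+\frac1{2\pi}\int_{-\pi}^{\pi}\log^+\Bigl|\frac AB(e^{it})\Bigr|\,dt.\tag{2}$$

## 2. Proof of Theorem 1

For nonzero $A\in\mathbb C[x]$ define the half-circle mean
$$H(A)=\frac1\pi\int_{-\pi/2}^{\pi/2}\log|A(e^{it})|\,dt .$$
Then $H(AB)=H(A)+H(B)$. By (2),
$$m\bigl(A(x)+yA(-x)\bigr)=H(A)\quad\text{if }\ |A(e^{it})|\ge|A(-e^{it})|\ \text{ for } |t|\le\tfrac\pi2.\tag{3}$$

Let
$$\operatorname{Ti}_2(w)=\sum_{j\ge0}\frac{(-1)^jw^{2j+1}}{(2j+1)^2}=\int_0^w\arctan v\,\frac{dv}v .$$
Formula (1) with $\theta=\pi/2$ gives
$$H(1+wx^n)=\frac{2\sin(n\pi/2)}{\pi n}\operatorname{Re}\operatorname{Ti}_2(w)\qquad(|w|\le1).\tag{4}$$
The termwise integration in (1) is valid even for $|w|=1$, since the series converges in $L^2$.

Put $G=\operatorname{Ti}_2(1)$ and $r=2-\sqrt3=\tan(\pi/12)$. We need a classical evaluation, known to Ramanujan (see [10, Chapter 2]):
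$$\operatorname{Ti}_2(r)=\tfrac23G+\tfrac\pi{12}\log r.\tag{5}$$
To prove it, let $I(\phi)=\int_0^\phi\log\tan\psi\,d\psi$. Then $\operatorname{Ti}_2(\tan\phi)=\phi\log\tan\phi-I(\phi)$ and $I(\pi/2-\phi)=I(\phi)$. Integrate the logarithm of
$$\tan3\psi=\tan\psi\,\tan(\pi/3-\psi)\,\tan(\pi/3+\psi)$$
over $[0,\pi/12]$. This gives $\frac13I(\pi/4)=I(\pi/12)+I(5\pi/12)-I(\pi/4)$. Hence $I(\pi/12)=\frac23I(\pi/4)=-\frac23G$, which is (5).

**The measure.** We have $P=A(x)+yA(-x)$, where
$$A(x)=(x^2+x+1)(x^2-4x+1)=(x^2-1)^2-3x(x^2+1).$$
Since $|A(\pm e^{it})|=|4\sin^2t\pm6\cos t|$, formula (3) applies. By (4),
$$H(x^2+x+1)=H(1-x^3)-H(1-x)=\frac{2G}{3\pi}+\frac{2G}\pi=\frac{8G}{3\pi}.$$
On $\mathbb T$ we have $|x^2-4x+1|=r^{-1}|1-rx|^2$. So (4) and (5) give
$$H(x^2-4x+1)=-\log r-\frac4\pi\operatorname{Ti}_2(r)=-\frac43\log r-\frac{8G}{3\pi}.$$
Adding these, $m(P)=\frac43\log(2+\sqrt3)$.

**It is not in $L$.** The number $2+\sqrt3$ is the fundamental unit of $\mathbb Q(\sqrt3)$. So $X^3-(2+\sqrt3)^4$ is irreducible over that field, and $e^{2\pi i/3}M(P)$ is a conjugate of $M(P)$. By (P), $M(P)\notin L$. By (B), $M(P)\in\overline L$.

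**Irreducible polynomials.** The polynomials $d=A(x)$ and $c=A(-x)$ are monic, reciprocal, squarefree and coprime, so they satisfy the hypotheses of (S). Hence, for large $n$, the non-cyclotomic part of $P(x,x^n)$ is irreducible. Its measure is $M(P(x,x^n))$, which tends to $M(P)$. ∎

## 3. Proof of Theorem 2

Fix $\theta\in(0,\pi)$. For a continuous, even, $2\pi$-periodic function $g$, put
$$g^\sharp(t)=2g(2t)-g(t-\theta)-g(t+\theta)+g(0)-g(2\theta).$$

**Lemma 5.** *The function $g^\sharp$ is even, $g^\sharp(\pm\theta)=0$, and*
$$\frac1{2\pi}\int_{-\theta}^\theta g^\sharp(t)\,dt=\frac\theta\pi\bigl(g(0)-g(2\theta)\bigr).$$

*Proof.* The first two claims follow by substitution. For the third, the integrals of $2g(2t)$ and of $g(t-\theta)+g(t+\theta)$ over $[-\theta,\theta]$ both equal $\int_{-2\theta}^{2\theta}g$. ∎

**Lemma 6.** *Suppose that $e^{i\theta}$ is algebraic and $\theta/\pi\notin\mathbb Q$. Then the group $\Gamma=\{a\in\mathbb Q_{>0}:a^{\theta/\pi}\text{ is algebraic}\}$ is cyclic, possibly trivial.*

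*Proof.* If $a,b\in\Gamma$ were multiplicatively independent, then (E) would fail for $(x_1,x_2)=(1,\theta/\pi)$ and $(y_1,y_2,y_3)=(i\pi,\log a,\log b)$. So $\Gamma$ is a subgroup of rank at most one of the free abelian group $\mathbb Q_{>0}$. ∎

Now take $\cos\theta=-3/4$, so that $\cos2\theta=1/8$. Since $2\cos\theta$ is not an algebraic integer, $\theta/\pi$ is irrational. Let
$$g(t)=\log|k+e^{it}|^2=\log 2k+\log(\kappa+\cos t),\qquad \kappa=\frac{k^2+1}{2k}>25 .$$
With $x=e^{it}$ we have
$$e^{g(t-\theta)+g(t+\theta)}=\tfrac14|2k^2-3kx+2x^2|^2,\qquad e^{g(0)-g(2\theta)}=a_k:=\frac{4(k+1)^2}{4k^2+k+4}.$$
Write $P_k=A_k+yB_k$ and $c=\cos t$. These identities give
$$\log|A_k/B_k|(e^{it})=\log(4+4c)+g^\sharp(t).\tag{6}$$

We claim that (6) is strictly increasing in $c\in(-1,1]$. The first term has derivative at least $1/2$. The second equals $2\log(\kappa+2c^2-1)-\log Q(c)$ plus a constant, where
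$$Q(c)=(\kappa+\cos(t-\theta))(\kappa+\cos(t+\theta))=\kappa^2-\tfrac32\kappa c+c^2-\tfrac7{16}\ge(\kappa-1)^2 .$$
Its derivative therefore has modulus at most
$$\frac8{\kappa-1}+\frac{3\kappa/2+2}{(\kappa-1)^2}<\frac12 .$$
This proves the claim.

Both terms of (6) vanish at $c=-3/4$. So, for $|t|\le\pi$, (6) is positive exactly when $|t|<\theta$. By (2) and Lemma 5,
$$M(P_k)=M(B_k)\,e^{m_0}\,a_k^{\theta/\pi},\qquad m_0=\frac1{2\pi}\int_{-\theta}^\theta\log(4+4\cos t)\,dt .$$
Here $M(B_k)$ is algebraic and $m_0$ does not depend on $k$. Hence the numbers $a_k$ for which $M(P_k)$ is algebraic all lie in one coset of $\Gamma$.

By Lemma 6, that coset has no accumulation point in $(0,\infty)$. But $a_k>1$ and $a_k\to1$. So only finitely many $M(P_k)$ are algebraic.

Finally,
$$a_{50}=\frac{4\cdot51^2}{10054},\qquad a_{51}=\frac{4\cdot52^2}{10459},\qquad a_{52}=\frac{4\cdot53^2}{10872}.$$
The valuations of $a_{50}/a_{52}$ and $a_{51}/a_{52}$ at the primes $(17,13)$ are $(2,0)$ and $(0,2)$. So these two quotients cannot both lie in the cyclic group $\Gamma$.

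For the last assertion, note that $M(P_k)\ge M(B_k)\to\infty$, and apply (B). ∎

## 4. Proof of Theorem 3

### 4.1. Dominant polynomials

Call $A\in\mathbb C[x]$ *regular* if it has no zero on $\mathbb T$. For regular $A\in\mathbb R[x]$ put
$$h_A(t)=\log|A(e^{it})/A(-e^{it})| .$$
This function is smooth. It vanishes at $\pm\pi/2$, because $|A(i)|=|A(-i)|$. Call $A$ *dominant* if $h_A(t)\ge\delta\cos t$ on $[-\pi/2,\pi/2]$ for some $\delta>0$. Formula (3) applies to dominant polynomials.

A smooth function $h$ vanishing at $\pm\pi/2$ satisfies $|h(t)|\le\frac\pi2\|h'\|_\infty\cos t$ on this interval. This has two consequences.

**(D1)** Dominance is an open condition on real polynomials of bounded degree.

**(D2)** If $A_0$ is dominant and $A\in\mathbb R[x]$ is regular, then $AA_0^K$ is dominant for all large integers $K$.

### 4.2. A family whose dilogarithms cancel

Let $\mathbf z=(z_{-1},z_0,\dots,z_5)\in(\mathbb C^*)^7$. Throughout this section, $k$ runs from $-1$ to $5$. Put $\varepsilon=\prod z_k$, and write
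$$\prod_k(X-z_k)=D(X)-\varepsilon E(X),\qquad C(iX)=E(X)-iD(X),\tag{7}$$
where $D$ is odd and $E$ is even. Then $D$ is monic of degree $7$ and $E(0)=1$.

The second equation defines a monic polynomial $C$ of degree $7$ with $C(0)=1$. Up to sign, its coefficients are those of $D$ and $E$. Define
$$A_{\mathbf z}(x)=(1+\varepsilon x)\prod_kC(z_kx),\qquad \Pi(\mathbf z)=\prod_kz_k^{2k}.$$
The coefficients of $A_{\mathbf z}$ are symmetric rational functions of $\mathbf z$ over $\mathbb Q$. The function $\Pi$ is not symmetric, and it has one negative exponent.

For small complex $\phi$ let $\mathbf z(\phi)=(\tan(\phi+k\pi/7))_k$. By de Moivre's formula, for $\phi\neq0$ this point has $C=(1+x)^7$ and $\varepsilon=-\tan7\phi$. The next lemma is a deformation of the classical multiplication formula for $\operatorname{Ti}_2$ [10, Chapter 2].

**Lemma 7.** *There is an open set $U\subset(\mathbb C^*)^7$, containing $\mathbf z(\phi)$ for all small complex $\phi\ne0$, such that for $\mathbf z\in U$ the polynomial $A_{\mathbf z}$ is regular and*
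$$e^{H(A_{\mathbf z})}=|\Pi(\mathbf z)|.$$
*Moreover, $A_{\mathbf z(\phi)}$ is dominant for small real $\phi<0$.*

*Proof.* **Linear factors.** Let $u(w)=H(1+wx)$. By (4), $u(w)=\frac2\pi\operatorname{Re}\operatorname{Ti}_2(w)$ for $|w|<1$. For $|w|>1$ we have $u(w)=\log|w|+u(1/w)$. Hence, for $|w|\neq0,1$,
$$u(w)+u(-w)=2\log^+|w|,\qquad du=\frac2\pi\operatorname{Re}\Bigl(\vartheta(w)\frac{dw}w\Bigr),\tag{8}$$
where $\vartheta(w)=\arctan w$ for $|w|<1$ and $\vartheta(w)=\frac\pi2-\arctan(1/w)$ for $|w|>1$. In both cases
$$e^{2i\vartheta(w)}=\frac{1+iw}{1-iw}.$$
Since $-\pi/4<k\pi/7<3\pi/4$, we also have $\vartheta(\tan(k\pi/7))=k\pi/7$.

**The set $U$.** Regard $(C,\varepsilon)$ as the parameters, where $C=\prod_{j=1}^7(1+a_jx)$ and $\prod a_j=1$. Let them range over the product $\mathcal B$ of a small ball about $(1+x)^7$ and a small disc about $0$.

At the centre of $\mathcal B$, the polynomial $D-\varepsilon E$ has the simple roots $\tan(k\pi/7)$. So on $\mathcal B$ its roots $z_k$ are holomorphic functions, with values in small disjoint discs about these points. Shrink $\mathcal B$ so that $|\varepsilon|<1$ and, for all $j$,
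$$|a_jz_k|<1\quad(k\le1),\qquad|a_jz_k|>1\quad(k\ge2).$$
Then $A=(1+\varepsilon x)\prod_{j,k}(1+a_jz_kx)$ is regular.

Let $U$ be the set of root vectors $\mathbf z$ obtained with $\varepsilon\ne0$. It is open, because $\mathbf z\mapsto(C,\varepsilon)$ is continuous on $(\mathbb C^*)^7$.

**The identity.** By (7), $C(\pm iz_k)=E(z_k)(1\mp i\varepsilon)$. These numbers are nonzero because $|a_jz_k|\ne1$. Therefore
$$\exp\Bigl(2i\sum_j\vartheta(a_jz_k)\Bigr)=\frac{C(iz_k)}{C(-iz_k)}=\frac{1-i\varepsilon}{1+i\varepsilon}.$$
So the continuous function $\sum_j\vartheta(a_jz_k)+\arctan\varepsilon$ on $\mathcal B$ takes values in $\pi\mathbb Z$. It therefore equals its value at the centre, which is $k\pi$.

Fix $C$ and vary $\varepsilon\ne0$. By (8) and the relation $\sum dz_k/z_k=d\varepsilon/\varepsilon$,
$$dH(A)=\frac2\pi\operatorname{Re}\Bigl(\arctan\varepsilon\,\frac{d\varepsilon}\varepsilon+\sum_k(k\pi-\arctan\varepsilon)\frac{dz_k}{z_k}\Bigr)=\sum_{k\ne0}2k\,d\log|z_k| .$$
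Thus $H(A)-\sum_{k\ne0}2k\log|z_k|$ is constant on the punctured disc. It is also continuous at $\varepsilon=0$.

At $\varepsilon=0$ the $z_k$ are the roots of the odd polynomial $D$. So $z_0=0$, $z_{-1}=-z_1$, $z_5=-z_2$ and $z_4=-z_3$. By (8) and $\prod a_j=1$,
$$H(A)=14\log|z_2z_3|=\sum_{k\ne0}2k\log|z_k| .$$
The constant is therefore zero.

**Dominance.** Let $\phi<0$ be small, and let $c=\cos t\in(0,1]$. For real $z\neq\pm1$,
$$h_{1+zx}(t)=\operatorname{artanh}\frac{2zc}{1+z^2}.$$
Put $\sigma=2\varepsilon/(1+\varepsilon^2)=-\sin14\phi\in(0,1)$. The numbers $s_k=2z_k/(1+z_k^2)=\sin(2\phi+2k\pi/7)$ are the seven distinct roots of $T_7(s)=\sigma$, where $T_n$ denotes the Chebyshev polynomial. Hence
$$\prod_k\frac{1+s_kc}{1-s_kc}=\frac{T_7(1/c)+\sigma}{T_7(1/c)-\sigma}.$$
Since $T_7(1/c)\ge1$, it follows that
$$h_{A_{\mathbf z(\phi)}}(t)=\operatorname{artanh}(\sigma c)+7\operatorname{artanh}\frac{\sigma}{T_7(1/c)}\ge\sigma c.\qquad∎$$

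### 4.3. Every positive algebraic number occurs

**Lemma 8.** *For every algebraic $\alpha>0$ there is a regular $A\in\mathbb Q[x]$ with $e^{H(A)}=\alpha$.*

*Proof.* Let $\mathcal S$ be the set of values $e^{H(A)}$ for regular $A\in\mathbb Q[x]$. It is closed under multiplication and contains $\mathbb Q_{>0}$.

Consider
$$\rho(\phi)=-\frac{z_{-1}(\phi)}{z_1(\phi)}=\frac{\tan(\pi/7-\phi)}{\tan(\pi/7+\phi)} .$$
We have $\rho(0)=1$ and $\rho'(0)\ne0$, and the local inverse $\rho^{-1}$ commutes with complex conjugation. Put $\mathbf w(b)=\mathbf z(\rho^{-1}(b))$. Choose $\delta\in(0,1)$ such that $\mathbf w(b)$ and $\mathbf w(1/b)$ lie in $U$ whenever $0<|b-1|<\delta$. Write $\mathbf z'$ for $\mathbf z$ with $z_{-1}$ and $z_1$ exchanged.

Let $F=\mathbb Q(\alpha^{1/8})\subset\mathbb R$, and let $\tau$ run over the embeddings $F\to\mathbb C$.

*Claim.* If $\beta\in F$ and $|\tau\beta-1|<\delta$ for all $\tau$, then $\beta^4\in\mathcal S$.

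We may assume $\beta\ne1$. Prescribe the target $\mathbf w(1/\beta)'$ at $\tau=\mathrm{id}$, and the target $\mathbf w(\tau\beta)$ at every other $\tau$. These targets are compatible with complex conjugation, and each satisfies $z_{-1}=-(\tau\beta)z_1$.

Since $F$ is dense in $F\otimes\mathbb R$, we can approximate their coordinates $z_0,\dots,z_5$ simultaneously by elements of $F$. Set $z_{-1}=-\beta z_1$. This gives $\mathbf z\in F^7$ with $\mathbf z'\in U$, and with $\tau\mathbf z\in U$ for all $\tau\ne\mathrm{id}$.

Now $A_{\mathbf z}=A_{\mathbf z'}$, whereas $\Pi(\mathbf z')=\beta^4\Pi(\mathbf z)$. By Lemma 7, the polynomial $A=\prod_\tau A_{\tau\mathbf z}\in\mathbb Q[x]$ is regular and
$$e^{H(A)}=\beta^4\,\bigl|\mathrm N_{F/\mathbb Q}\,\Pi(\mathbf z)\bigr| .$$
Dividing $A$ by this nonzero rational norm proves the claim.

The number $\gamma=\alpha^{1/4}$ is a square in $F$, so it lies in the identity component of $(F\otimes\mathbb R)^*$. For large $n$ it has an $n$th root in that group as close to $1$ as we like. Approximate this root by $\beta\in F$, so closely that both $\beta$ and $\gamma\beta^{-n}$ satisfy the hypothesis of the claim. Then
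$$\alpha=(\beta^4)^n(\gamma\beta^{-n})^4\in\mathcal S.\qquad∎$$

### 4.4. Clearing denominators

Let $\mathcal O$ be the ring of rationals with denominator coprime to $q$. Every coset of $q^2\mathcal O$ is dense in $\mathbb R$. An element of $\mathcal O$ congruent to $\pm1$ modulo $q$ is a unit. Fix a small real $\phi<0$, and choose two rational points of $U$ close to $\mathbf z(\phi)$ as follows.

*First point.* Take all $z_k\equiv1\pmod{q^2\mathcal O}$, and put $A_0=A_{\mathbf z}$. Since $\varepsilon$ is a unit, $A_0\in\mathcal O[x]$. By Lemma 7 and (D1), $A_0$ is dominant and $e^{H(A_0)}\in\mathcal O^*$.

*Second point.* Take
$$(z_{-1},z_0,\dots,z_5)\equiv(q,1,-1,1,-1,1,-1)\pmod{q^2\mathcal O},$$
and put $A_1=A_{\mathbf z}$. Then $z_{-1}$ and $\varepsilon$ lie in $q\mathcal O^*$, and the other $z_k$ are units.

Modulo $q$, the product $\prod(X-z_k)$ is the odd polynomial $X(X^2-1)^3$. So its even part $-\varepsilon E$ is divisible by $q$. Hence $E$, $C$ and $A_1$ have coefficients in $\mathcal O$. The exponent of $z_{-1}$ in $\Pi$ is $-2$, so Lemma 7 gives
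$$e^{H(A_1)}\in q^{-2}\mathcal O^* .$$

*Proof of Theorem 3.* Take $A$ from Lemma 8, and choose $j\ge0$ with $q^{2j}A\in\mathcal O[x]$. By (D2), for large $K$ the polynomial
$$B_0=q^{2j}A\,A_1^{\,j}A_0^K\in\mathcal O[x]$$
is dominant. Moreover $e^{H(B_0)}=v\alpha$ for some positive $v\in\mathcal O^*$.

Choose a positive integer $d$, coprime to $q$, that clears the denominators of $B_0$ and $v$. Put $B=dB_0$ and $N=dv$. By (3), $M(B(x)+yB(-x))=N\alpha$. ∎

## 5. Proof of Theorem 4

If $\theta/\pi$ is rational, then $a^{\theta/\pi}$ is algebraic and Theorem 3 applies. So assume $\theta/\pi$ is irrational.

Let $\Lambda$ be the group of logarithms of positive algebraic numbers, and let
$$\mathcal C=\{m(P):0\ne P\in\mathbb Q[x,y]\}.$$
The set $\mathcal C$ is closed under addition, and $\Lambda\subseteq\mathcal C$ by Theorem 3.

It suffices to prove that $\frac\theta\pi\log a\in\mathcal C$. Indeed, clearing denominators then gives $N'a^{\theta/\pi}\in L_2$ for some positive integer $N'$. Theorem 3 gives $N/N'\in L_2$ with $N$ coprime to $q$, and we multiply the two.

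For nonzero $R\in\mathbb Q(c)$ put
$$\mu(R)=\frac1{2\pi}\int_{-\pi}^\pi\log^+|R(\cos t)|\,dt .$$
Write $R((x+x^{-1})/2)=A/B$ with $A,B\in\mathbb Q[x]$. Since $-m(B)\in\Lambda$, formula (2) gives
$$\mu(R)=m(A+yB)-m(B)\in\mathcal C.\tag{9}$$

**Step 1: a function that changes sign at $\pm\theta$.** Let $c_0=\cos\theta$. For odd $n\geq1$ put
$$R_{\theta,n}(c)=\frac{2T_n(X)+1}{2T_n(X)-1},\qquad X=\frac{1-c_0c}{c-c_0}.$$
We have $X\ge1$ on $(c_0,1]$ and $X\le-1$ on $[-1,c_0)$, and $X$ has a simple pole at $c_0$. So $R_{\theta,n}>0$ on $[-1,1]$, and
$$\frac{\log R_{\theta,n}(c)}{(c-c_0)^n}\ \text{ extends to a positive continuous function on }[-1,1].\tag{10}$$

Substitute $s=\sin\frac{\theta+t}2\big/\sin\frac{\theta-t}2$, which maps $(-\theta,\theta)$ onto $(0,\infty)$. Then $X=(s+s^{-1})/2$ and $e^{i(t-\theta)}=b_\theta(s)$, where
$$b_\theta(s)=\frac{s+e^{-i\theta}}{s+e^{i\theta}}.$$
With $W(s)=(s^2+s+1)/(s^2-s+1)$, we obtain
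$$2\pi\mu(R_{\theta,n})=\int_0^\infty\log W(s^n)\,d\arg b_\theta(s).\tag{11}$$

**Step 2: its contribution can be cancelled.** Since $\theta/\pi$ is irrational, we can choose an odd $n\geq1$ with $\sin n\theta<0$. Define $\theta'\in(0,\pi)$ by $\theta'\equiv-n\theta\pmod{2\pi}$. Then $\cos\theta'\in\mathbb Q$. We claim that
$$n\mu(R_{\theta,n})+\mu(R_{\theta',1})\in\Lambda.\tag{12}$$

Let $f(s)=W(s^n)$, and consider the standard regulator form
$$\eta=\log|f|\,d\arg b_\theta-\log|b_\theta|\,d\arg f .$$
It is closed on the Riemann sphere minus the zeros and poles of $f$ and $b_\theta$. Suppose that $f\sim\lambda(s-s_0)^j$ and $b_\theta\sim\nu(s-s_0)^l$ at one of these points. Then the integral of $\eta$ around $s_0$ is $2\pi\log|\lambda^l/\nu^j|$. Since $\lambda$ and $\nu$ are algebraic, all periods of $\eta$ lie in $2\pi\Lambda$.

Consider the $n$ rays $\zeta\cdot[0,\infty]$ with $\zeta^n=1$. On each of them $f$ is positive and finite. Also $b_\theta$ is finite and nonzero there, because $\theta/\pi\notin\mathbb Q$. The rays have common endpoints, so the integrals of $\eta$ along them, namely
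$$\int_0^\infty\log W(s^n)\,d\arg b_\theta(\zeta s),$$
are all congruent to (11) modulo $2\pi\Lambda$.

Since $n$ is odd, $\prod_\zeta b_\theta(\zeta s)=b_{n\theta}(s^n)=1/b_{\theta'}(s^n)$. So the sum of these $n$ integrals is $-2\pi\mu(R_{\theta',1})$. This proves (12).

Write $R=R_{\theta,n}$. By (9) and (12),
$$-n\mu(R)\in\mathcal C.\tag{13}$$

**Step 3: inserting $a$.** Let $c_2=\cos2\theta\ne1$, and put
$$V(c)=\frac{(c-1)^{2n}+a(c-c_2)^{2n}}{(c-1)^{2n}+(c-c_2)^{2n}},\qquad g(t)=\log V(\cos t).$$
Then $g(t)=\log a+O(t^{2n})$ near $0$, and $g(t)=O((t-2\theta)^{2n})$ near $2\theta$. Hence $g^\sharp(t)=O((t-\theta)^{2n})$ near $\theta$.

With $c=\cos t$, the numbers $\cos(t\pm\theta)$ have sum $2c_0c$ and product $c^2+c_0^2-1$. So $g^\sharp(t)=\log S(c)$ for some $S\in\mathbb Q(c)$ that is positive on $[-1,1]$. Moreover, $\log S(c)=O((c-c_0)^{2n})$.

By (10), for large $K$ the function $\log(R^{nK}S)$ has the sign of $c-c_0$ on $[-1,1]$. Lemma 5 therefore gives
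$$\mu(R^{nK}S)=Kn\mu(R)+\frac\theta\pi\log a .$$
By (9) and (13), $\frac\theta\pi\log a\in\mathcal C$. ∎

**Remark.** By [11], $m(P)$ is the entropy of the algebraic $\mathbb Z^2$-action defined by $P$. By Yuzvinskii's formula, the entropy of an automorphism of a finite-dimensional torus or solenoid lies in $\log L$. So Theorems 1 and 2 give algebraic $\mathbb Z^2$-actions whose entropy is finite and is not the entropy of any such automorphism.
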